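# Height pairings and the undecidability of all Kummer towers over $\mathbb F_p(t)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martínez-Ranero and Utreras proved, assuming a consequence of resolution of singularities, that certain infinite towers of Kummer extensions of $\mathbb F_q(t)$ are undecidable. We prove unconditionally that every tower of Kummer extensions of a global function field is undecidable. More generally, for each prime $\ell$, including $\ell=p$, one formula defines $\mathbb F_p[t]$ in every $\ell$-bounded algebraic extension of $\mathbb F_p(t)$. This removes the hypothesis of an infinite constant field from a theorem of Shlapentokh and Springer. The same method defines $\mathbb Z$ in the ring of integers of every totally real field. We also make the Siegel theorem of Martínez-Ranero and Utreras unconditional.

## 1. Introduction

Unless stated otherwise, "undecidable" refers to the first-order theory in the language of rings, without parameters.

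Let $L$ be an algebraic extension of $\mathbb F_p(t)$, not necessarily separable. It is the directed union of its *global subfields*, the subfields that are global function fields. A *place* of $L$ is a nontrivial valuation up to equivalence. A *pole* of $a\in L$ is a place $v$ with $v(a)<0$.

**Definition.** Let $\ell$ be a prime, possibly equal to $p$. A place $v$ of $L$ is *$\ell$-bounded* if there is a global subfield $F$ such that the local degree $[F'_v:F_v]$ is prime to $\ell$ for all global subfields $F'\supseteq F$. For $N\ge2$, the field $L$ is *$N$-bounded* if every place of every global subfield has an extension to $L$ that is $\ell$-bounded for some prime $\ell\mid N$.

Conditions of this kind were introduced by Shlapentokh [Sh]. The papers [MSU] and [SS] use them with $N=\ell\ne p$.

### Previous results

Rumely [Ru] defined polynomial rings uniformly in global function fields. The following results concern infinite extensions.

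* Martínez-Ranero, Salcedo and Utreras [MSU] proved that $\mathbb F_{p^a}(t^{r^{-\infty}})$ is undecidable for odd $p$ and certain primes $r$.
* Let $q$ be odd and $n\mid q-1$. Let $K_{\rm inf}$ be generated over $\mathbb F_q(t)$ by the $n$-th roots of all monic irreducible polynomials of degree divisible by $n$. Martínez-Ranero and Utreras [MU] proved that $K_{\rm inf}$ is undecidable in the language with a constant for $t$. They assume a hypothesis (R4), which would follow from resolution of singularities.
* Shlapentokh and Springer [SS] proved, for $\ell\neq p$, that an $\ell$-bounded field with *infinite constant field* defines $\mathbb F_p[t]$ with parameters and is undecidable. They also obtain undecidability when some prime is inert or totally ramified. Neither case covers the infinite extension $K_{\rm inf}$, which has finite constant field and bounded local degrees.

The recent existential definitions of Pasten–Vidaux [PV] and Fehm [Fe] concern global function fields and constant extensions of $\mathbb F_p(t)$. They do not treat these towers.

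### New results

**Theorem A.** *For every prime $p$ and every $N\geq 2$ there is a formula $\theta_{p,N}(z,t)$ in the language of rings with the following property. For every $N$-bounded field $L$ of characteristic $p$ and every $t\in L$ transcendental over $\mathbb F_p$,*
$$\{z\in L: L\models\theta_{p,N}(z,t)\}=\mathbb F_p[t].$$
*Moreover, the theory of $(\mathbb Z,+,\cdot)$ is many-one reducible to the theory of $L$ without parameters. In particular, every $N$-bounded field is undecidable.*

**Corollary B.** *The conclusions of Theorem A hold for the following extensions of any global function field $K_0$.*

1. *The union of any tower $K_0\subseteq K_1\subseteq\cdots$ of finite Galois steps, provided some prime divides only finitely many of the degrees $[K_{i+1}:K_i]$.*
2. *The union of any tower of Kummer extensions $K_{i+1}=K_i(\sqrt[n_i]{a_i})$, where $a_i\in K_i$ and $K_i$ contains a primitive $n_i$-th root of unity. The exponents $n_i$ need not be bounded.*
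3. *Any compositum of extensions of $K_0$ of bounded degree.*

In particular, $K_{\rm inf}$ is undecidable without (R4), without a constant for $t$, and also in characteristic $2$.

Theorem A rests on a result that needs no hypothesis on the extension. Let $L^\sharp$ be the field $L$ expanded by the binary relation
$$\operatorname{Pole}(a,b)\iff a\text{ and }b\text{ have a common pole}.$$

**Theorem C.** *For every prime $p$ there is a formula $\theta_p(z,t)$ that defines $\mathbb F_p[t]$ in $L^\sharp$, for every field $L$ of transcendence degree one over $\mathbb F_p$ and every transcendental $t\in L$. The theory of $(\mathbb Z,+,\cdot)$ is many-one reducible to that of $L^\sharp$.*

The argument of [MU] is modelled on J. Robinson's work on totally real rings of integers [Ro]. Such rings were known to be undecidable under additional hypotheses, for example when they have a JR-number [Ro], or when the field is non-big [MRS1] or abelian [MRS2]; see also [Sp]. Our method settles the general case and its function field analogue.

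**Theorem D.**

1. *One formula without parameters defines $\mathbb Z$ in the ring of integers of every totally real algebraic extension of $\mathbb Q$. Hence all these rings are undecidable.*
2. *Let $\mathcal O$ be the integral closure of $\mathbb F_p[t]$ in an algebraic extension $L$ of $\mathbb F_p(t)$. Suppose that, for some prime $\ell$, every pole of $t$ in $L$ is $\ell$-bounded. Then $\mathbb F_p[t]$ is definable in $\mathcal O$ with parameter $t$, and $\mathcal O$ is undecidable.*

The other main theorem of [MU] is the following statement, proved there under (R4) for separable extensions in odd characteristic. Its meaning is recalled in §6.

**Theorem E.** *Let $\mathfrak p$ be a place of a global function field $K$. The $\mathfrak p$-Pythagoras numbers of all finite extensions of $K$ are uniformly bounded.*

We make no claim about the undecidability of existential theories.

### Method

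Earlier proofs typically construct large definable finite sets, or use an elliptic curve whose group of points stays finitely generated in the tower. We instead use the height pairing to define a rank one subgroup of $E(L)$, whatever the rank of $E(L)$.

Modelling $\mathbb Z$ on the multiples of a point is due to Denef [De], and the use of Frobenius orbits follows Pheidas [Ph]. Garcia-Fritz, Pasten and Vidaux [GPV] used canonical heights and height comparisons to interpret arithmetic over $\mathbb Q$. Our definition of poles combines Shlapentokh's boundedness idea with the central simple algebra method of Poonen [Po] and Dittmann [Di].

## 2. Two general facts

The first lemma is a discrete form of the fact that a ray is its own double dual cone.

**Lemma 2.1.** *Let $G$ be an abelian group with a symmetric biadditive form $\langle\ ,\ \rangle:G\times G\to\mathbb R$ that is positive definite on $G\otimes\mathbb R$. Let $\Phi$ be a binary relation on $G$ such that:*

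* *(a) $\Phi(P,R)$ and $\Phi(P',R)$ imply $\Phi(P+P',R)$;*
* *(b) $\Phi(P,R)$ implies $\langle P,R\rangle\ge0$;*
* *(c) if $\langle P,R\rangle>0$, then $\Phi(P,mR)$ holds for some $m\geq1$.*

*For a non-torsion element $Q\in G$, put*
$$C(Q)=\{P\in G:\ \forall R\in G\ (\Phi(Q,R)\to\Phi(P,R))\}.$$
*Then $nQ\in C(Q)$ for all $n\ge1$. Every $P\in C(Q)$ satisfies $aP=bQ$ for some integers $a\geq 1$ and $b$.*

*Proof.* The first assertion follows from (a).

Suppose $P$ satisfies no relation $aP=bQ$ with $a\geq1$. Then $P$ and $Q$ span a plane in $G\otimes\mathbb R$, on which the linear forms $\langle Q,\cdot\rangle$ and $\langle P,\cdot\rangle$ are independent. The conditions $\langle Q,R\rangle>0>\langle P,R\rangle$ therefore define a nonempty open cone in this plane. So they hold for some $R\in\mathbb ZP+\mathbb ZQ$.

By (c), $\Phi(Q,mR)$ holds for some $m\geq1$. By (b), $\Phi(P,mR)$ fails. Hence $P\notin C(Q)$. ∎

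Let $E$ be an elliptic curve in Weierstrass form, with origin $o$. Put $\mathcal L=x^*\mathcal O(1)=\mathcal O(2(o))$. For a point $P$, put
$$\mathbf x(P)=(1,x(P))\quad\text{if }P\neq o,\qquad \mathbf x(o)=(0,1).$$

For a variety $X$ and morphisms $P,R:X\to E$, put
$$\Lambda(P,R)=(P+R)^*\mathcal L-(P-R)^*\mathcal L\ \in\operatorname{Pic}(X).$$

**Lemma 2.2.** *The map $\Lambda$ is symmetric and biadditive, and $\Lambda(P,P)=4P^*\mathcal L$.*

*Proof.* By the theorem of the cube [Mu, §§6, 10], the symmetric map
$$B(P,R)=(P+R)^*\mathcal L-P^*\mathcal L-R^*\mathcal L$$
is biadditive. Since $[-1]^*\mathcal L\cong\mathcal L$, we have $\Lambda(P,R)=B(P,R)-B(P,-R)=2B(P,R)$. Also $B(P,P)=-B(P,-P)=2P^*\mathcal L$. ∎

## 3. Proof of Theorem C

In this section $L$ is any field of transcendence degree one over $\mathbb F_p$. "Definable" means definable in $L^\sharp$ by a formula without parameters that depends only on $p$.

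### 3.1. Comparing divisors

Every place of a global subfield extends to $L$, and every place of $L$ restricts to a place of each global subfield. By Riemann–Roch, every place of a global function field is the only pole of some element of that field. An element $a$ is transcendental over $\mathbb F_p$ if and only if $\operatorname{Pole}(a,a)$.

For a nonzero tuple $\mathbf a$, put $v(\mathbf a)=\min_i v(a_i)$. Write $\mathbf a\preceq\mathbf b$ if $v(\mathbf a)\le v(\mathbf b)$ for every place $v$.

**Lemma 3.1.** *The following relations are definable, for tuples of any fixed length:*

1. *every pole of $a$ is a pole of $b$;*
2. *$a_1,\dots,a_n$ have a common pole;*
3. *$\mathbf a\preceq\mathbf b$.*

*Moreover, if $L'=L[Y]/(g)$ is a quadratic field extension, then $L'^\sharp$ is interpretable in $L^\sharp$, uniformly in the coefficients of $g$.*

*Proof.* Relation (1) implies $\forall c\,(\operatorname{Pole}(a,c)\to\operatorname{Pole}(b,c))$. For the converse, take a global subfield $F$ containing $a,b$. For each pole $w$ of $a$ in $F$, apply the formula to an element $c\in F$ whose only pole is $w$.

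Similarly, (2) holds if and only if there is a transcendental $c$ all of whose poles are poles of every $a_i$.

Relation (3) says that, for each $b_j\ne0$, the elements $b_j/a_i$ with $a_i\neq0$ have no common pole.

Interpret the field $L'$ on $L^2$ in the usual way. Let $\sigma$ be its nontrivial $L$-automorphism, or the identity if $L'/L$ is inseparable. For a nonzero tuple $\mathbf a$ from $L'$, let $\mathrm N(\mathbf a)$ be the tuple of coefficients of
$$\Big(\sum a_iX_i\Big)\Big(\sum\sigma(a_i)X_i\Big)\in L[X_1,X_2,\dots].$$
If $v'$ extends a valuation $v$ of $L$, then Gauss's lemma gives $v(\mathrm N(\mathbf a))=v'(\mathbf a)+v'(\sigma\mathbf a)$. For the concatenated tuple $(\mathbf a,\mathbf b)$ we have $v'(\mathbf a,\mathbf b)\le v'(\mathbf a)$, with equality exactly when $v'(\mathbf a)\le v'(\mathbf b)$. Hence
$$\mathbf a\preceq\mathbf b\text{ in }L'\iff \mathrm N(\mathbf a)\preceq \mathrm N(\mathbf a,\mathbf b)\text{ in }L.$$
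Finally, $\operatorname{Pole}(a,b)$ holds in $L'$ if and only if $ab\neq0$ and $(a^{-1},b^{-1})\not\preceq(1)$. ∎

### 3.2. The multiples of a point

Fix an elliptic curve $E/\mathbb F_p$ with $\#E(\mathbb F_p)=p+1$. One exists for every $p$ by [Wa, Theorem 4.1]. Its Frobenius endomorphism $\varphi(x,y)=(x^p,y^p)$ has trace zero, so $\varphi^2=[-p]$. Therefore
$$x(p^mP)=x(P)^{p^{2m}}\qquad(P\neq o,\ m\ge0).\tag{1}$$

The torsion points of $E(L)$ are exactly the points algebraic over $\mathbb F_p$. In particular, they form a definable set.

Let $F$ be a global subfield, with smooth projective curve $X_F$. A point $P\in E(F)$ is a morphism $X_F\to E$. The class $P^*\mathcal L$ is represented by the divisor
$$D(P)=-\sum_w w(\mathbf x(P))\,(w),$$
where $w$ runs over the normalized valuations of $F$. If $P$ is torsion, then $D(P)=0$. Otherwise $D(P)=2P^*(o)$, which is effective and nonzero.

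Fix a transcendental $t_0\in L$. For $P,R\in E(F)$ with $t_0\in F$, put
$$\langle P,R\rangle=\frac{\deg\Lambda(P,R)}{[F:\mathbb F_p(t_0)]},$$
with degrees taken over $\mathbb F_p$. This does not depend on $F$. By Lemma 2.2 it is a symmetric biadditive form on $E(L)$, with $\langle P,P\rangle>0$ for non-torsion $P$. Since its values are rational, it is positive definite on $E(L)\otimes\mathbb R$.

Consider the definable relation
$$\Phi(P,R)\iff\exists z\in L^\times\ \ \mathbf x(P+R)\preceq z\,\mathbf x(P-R).$$
The condition on $z$ says that $\operatorname{div}(z)+D(P+R)-D(P-R)\ge0$. So $\Phi(P,R)$ holds if and only if $\Lambda(P,R)$ is the class of an effective divisor on $X_F$ for all sufficiently large $F$.

The hypotheses of Lemma 2.1 hold:

* (a) holds because $\Lambda$ is biadditive and sums of effective divisors are effective.
* (b) holds because effective divisors have nonnegative degree.
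* (c) holds because, by Riemann–Roch, a large multiple of a class of positive degree is effective.

Thus the sets $C(Q)$ of Lemma 2.1 are uniformly definable. We now cut them down to exact multiples.

**Proposition 3.2.** *Let $P,Q\in E(L)$, with $Q$ non-torsion and $P\ne o$. Then $P\in\mathbb ZQ$ if and only if*
$$P\in C(Q)\cup -C(Q)\quad\text{and}\quad\mathbf x(P)\preceq\mathbf x(Q).$$

*Proof.* Work over a global subfield $F$ with $P,Q\in E(F)$. The last condition says that $D(P)\ge D(Q)$.

Suppose $P=nQ$ with $n\neq0$. The first condition holds by Lemma 2.1. The second holds because $[n]^*(o)\ge(o)$.

Conversely, assume both conditions. Then $D(P)\neq0$, so $P$ is non-torsion. By Lemma 2.1 there are coprime integers $a\geq1$ and $b\ne0$ such that $aP-bQ$ is torsion, hence constant. At a place in the support of $D(Q)$, both $Q$ and $P$ reduce to $o$. Reduction is injective on constant points, so $aP=bQ$.

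Choose integers $r,s$ with $ra+sb=1$, and put $S=rQ+sP$. Then $aS=Q$ and $bS=P$. The morphism $S:X_F\to E$ is finite and surjective, and
$$2S^*\big([b]^*(o)-[a]^*(o)\big)=D(P)-D(Q)\ge0.$$
Hence $[b]^*(o)\ge[a]^*(o)$. This means that $E[a]\subseteq E[b]$ as subgroup schemes. So $E[a]$ is killed by $ra+sb=1$. Since $E[a]$ has order $a^2$, we get $a=1$ and $P=bQ$. ∎

**Proposition 3.3.** *The following relation in $(Q,P,Q',P')$ is definable: $Q$ and $Q'$ are non-torsion, and $(P,P')=(nQ,nQ')$ for some $n\in\mathbb Z$.*

*Proof.* Let $M(Q,P)$ mean "$Q$ is torsion or $P\in\mathbb ZQ$". This is definable by Proposition 3.2. For non-torsion $Q,Q'$, we claim that the relation is equivalent to
$$M(Q,P)\wedge M(Q',P')\wedge M(Q+Q',P+P')\wedge M(\varphi Q+Q',\varphi P+P').$$
These conditions are clearly necessary. Suppose they hold, and write $P=nQ$ and $P'=n'Q'$.

The points $Q$ and $\varphi Q$ are linearly independent, because $(a+b\varphi)Q=o$ implies $(a^2+pb^2)Q=o$. So $Q'$ is independent of some $Q_1\in\{Q,\varphi Q\}$. The third or fourth condition gives
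$$nQ_1+n'Q'=k(Q_1+Q')$$
for some $k\in\mathbb Z$. Hence $n=k=n'$. ∎

### 3.3. Arithmetic and Frobenius

Let $Q$ be non-torsion, and identify $\mathbb Z$ with $\mathbb ZQ$. Addition is the group law. For $b\neq0$, we have $ab=c$ if and only if $(Q,aQ,bQ,cQ)$ satisfies the relation of Proposition 3.3. Thus $(\mathbb Z,+,\cdot)$ is interpreted on $\mathbb ZQ$, uniformly in $Q$.

Every transcendental $t\in L$ is the $x$-coordinate of a non-torsion point over an extension of degree at most two. By Lemma 3.1, we can therefore compute from each sentence $\sigma$ of arithmetic a formula $\sigma^*(t)$ such that, for all transcendental $t$,
$$\mathbb Z\models\sigma\iff L^\sharp\models\sigma^*(t).$$
The map $\sigma\mapsto\exists t\,(\operatorname{Pole}(t,t)\wedge\sigma^*(t))$ is the reduction asserted in Theorem C.

**Lemma 3.4.** *The set $\{(t^{p^m},z^{p^m}):m\geq1\}$ is definable, uniformly in transcendental $t,z\in L$.*

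*Proof.* After at most two quadratic extensions, which Lemma 3.1 permits, there are points $Q,Q'$ with $x$-coordinates $t,z$. The set of powers of $p$ is definable in $(\mathbb Z,+,\cdot)$. By Proposition 3.3, the set $\{(p^mQ,p^mQ'):m\ge0\}$ is therefore definable from $Q,Q'$.

By (1), taking $x$-coordinates gives $\{(t^{p^{2m}},z^{p^{2m}}):m\geq0\}$. Now raise both coordinates to the power $p$, or both to the power $p^2$. ∎

### 3.4. The polynomial ring

**Lemma 3.5.** *Let $t\in L$ be transcendental and let $z\in L$. Then $z\in\mathbb F_p[t]$ if and only if*
$$\frac{z^{p^m}-z}{t^{p^m}-t}$$
*is integral over $\mathbb F_p[t]$ for every $m\geq1$.*

*Proof.* If $z=f(t)$, then $z^{p^m}-z=f(t^{p^m})-f(t)$ is divisible by $t^{p^m}-t$.

Conversely, put $A=\mathbb F_p[t]$ and $F=\mathbb F_p(t,z)$. Let $B$ be the integral closure of $A$ in $F$; it is a finite $A$-module. The case $m=1$ shows that $z^p-z\in B$, so $z\in B$. Let $f\in A[Z]$ be the minimal polynomial of $z$, of degree $d$.

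Since $B/A[z]$ is a finitely generated torsion $A$-module, all but finitely many primes $\pi$ of $A$ satisfy
$$B/\pi B\cong(A/\pi)[Z]/(\bar f).$$
Take such a $\pi$, and let $m=\deg\pi$. Then $\pi$ divides $t^{p^m}-t$, so $z^{p^m}-z\in\pi B$. Hence $\bar f$ divides $Z^{p^m}-Z$, and $\pi$ has $d$ distinct prime factors of residue degree one in $B$.

The zeta function of $F$ thus equals $\zeta_{\mathbb F_p(t)}(s)^d$ up to finitely many Euler factors. The zeta function of a global field has a simple pole at $s=1$. So $d=1$ and $z\in A$. ∎

An element is integral over $\mathbb F_p[t]$ if and only if all its poles are poles of $t$. So, for transcendental $z$, the criterion of Lemma 3.5 is definable by Lemmas 3.1 and 3.4. An element $z$ algebraic over $\mathbb F_p$ lies in $\mathbb F_p[t]$ if and only if $z^p=z$. This gives $\theta_p$ and completes the proof of Theorem C. ∎

## 4. Defining poles in the language of rings

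Let $A$ be a central simple algebra of prime degree $\ell$ over a field. Put
$$S(A)=\{\operatorname{Trd}(\alpha):\alpha\in A,\ \operatorname{Nrd}(\alpha)=1\}.$$
Put $T(A)=S(A)$ if $\ell>2$, and $T(A)=S(A)-S(A)$ if $\ell=2$. We use the following result, in which $\ell$ may equal the characteristic.

**Theorem 4.1** (Dittmann [Di, Proposition 2.9]). *Let $A$ be a central simple algebra of prime degree over a global function field $F$. Let $\Delta(A)$ be the finite set of places at which $A$ does not split. Then*
$$T(A)=\bigcap_{w\in\Delta(A)}\mathcal O_w,$$
*where $\mathcal O_w\subseteq F$ is the valuation ring and the empty intersection is $F$.*

Let $\beta_\ell(a,b)$ be the following statement about elements of $L$:

> $ab\ne0$, and there is a central simple $L$-algebra $A$ of degree $\ell$ such that $1\notin a^{-1}T(A)+b^{-1}T(A)$.

This is a formula in the language of rings. Indeed, we quantify over $A$ through its structure constants, and being central simple is a first-order condition on them. The reduced characteristic polynomial of $\alpha$ is the unique monic polynomial whose $\ell$-th power is the characteristic polynomial of left multiplication by $\alpha$. So reduced trace and reduced norm are definable.

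**Proposition 4.2.** *Let $L$ be algebraic over $\mathbb F_p(t)$, and let $a,b\in L$.*

1. *If $\beta_\ell(a,b)$ holds, then $a$ and $b$ have a common pole.*
2. *If $a$ and $b$ have an $\ell$-bounded common pole, then $\beta_\ell(a,b)$ holds.*

*Proof.* (1) Suppose $a,b\neq0$ have no common pole. Any $A$ has the form $A_0\otimes_FL$, where $A_0$ is central simple over a global subfield $F$ containing $a,b$.

By Theorem 4.1, $T(A_0)$ is either $F$ or a semilocal Dedekind domain whose maximal ideals correspond to $\Delta(A_0)$. The fractional ideal generated by $a^{-1}$ and $b^{-1}$ has order at most $0$ at each of these, so it contains $1$. Since $T(A_0)\subseteq T(A)$, the formula $\beta_\ell(a,b)$ fails.

(2) Let $v$ be an $\ell$-bounded common pole, and let $F$ be a global subfield witnessing its boundedness. By class field theory, there is a division algebra $A_0/F$ of degree $\ell$ with invariant $1/\ell$ at $v|_F$, invariant $-1/\ell$ at one other place, and invariant $0$ elsewhere.

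For each global subfield $F'\supseteq F$, the invariant of $A_0\otimes F'$ at $v|_{F'}$ is $[F'_v:F_v]/\ell$. This is nonzero in $\mathbb Q/\mathbb Z$. Put $A=A_0\otimes_FL$. By Theorem 4.1,
$$T(A)=\bigcup_{F'}T(A_0\otimes F')\subseteq\mathcal O_v.$$
So every element of $a^{-1}T(A)+b^{-1}T(A)$ has positive value at $v$, and $1$ is not among them. ∎

**Proof of Theorem A.** Let $L$ be $N$-bounded. Suppose $a,b$ have a common pole. Restrict it to a global subfield containing $a,b$, and extend the restriction to a place of $L$ that is $\ell$-bounded for some $\ell\mid N$. This place is again a common pole. By Proposition 4.2,
$$\operatorname{Pole}(a,b)\iff\bigvee_{\ell\mid N}\beta_\ell(a,b).$$
Substituting this into Theorem C proves Theorem A. ∎

**Proof of Corollary B.** In a finite normal extension, local degrees divide the global degree. Local degrees are also multiplicative in towers. So in (1) every place is $\ell$-bounded for the given prime $\ell$.

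In (2), each step is Galois of degree dividing $n_i$, and $p\nmid n_i$. So (1) applies with $\ell=p$.

In (3), let $d$ bound the degrees, and take a prime $\ell>\max(d,p)$. Every finite subextension lies in a normal extension of $K_0$ of degree prime to $\ell$. So again every place is $\ell$-bounded. ∎

**Proof of Theorem D(2).** The fraction field $L$ is interpretable in $\mathcal O$. Nonzero $a,b\in L$ have a common pole that is not a pole of $t$ if and only if $1\notin a^{-1}\mathcal O+b^{-1}\mathcal O$. This follows by working in the Dedekind domains $\mathcal O\cap F$, for global subfields $F$ containing $t,a,b$.

By Proposition 4.2, the disjunction of this condition with $\beta_\ell(a,b)$ defines $\operatorname{Pole}$. Now apply Theorem C. ∎

## 5. Totally real rings of integers

We prove Theorem D(1). Let $L$ be a totally real algebraic extension of $\mathbb Q$, with ring of integers $\mathcal O_L$. All formulas below are independent of $L$.

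The field $L$ is interpretable in $\mathcal O_L$. By Siegel's theorem, an element of $L$ is totally nonnegative if and only if it is a sum of four squares in $L$. So total nonnegativity is definable, as in [Ro].

Take $E:y^2=x^3-2$ and $Q=(3,5)$. The point $Q$ is non-torsion by the Nagell–Lutz theorem, since $x(2Q)=129/100$. Also $E(\mathbb R)\cong\mathbb R/\mathbb Z$.

For a place $w$ of a number field $F\subseteq L$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. Put $n_w=[F_w:\mathbb Q_w]/[F:\mathbb Q]$. Let $\|\cdot\|_w$ be the maximum norm on $F^2$ if $w$ is finite, and the Euclidean norm if $w$ is real. For $P,R\in E(F)$, put
$$\lambda_w(P,R)=\log\|\mathbf x(P+R)\|_w-\log\|\mathbf x(P-R)\|_w.$$

Let $\hat h$ be the canonical height attached to $\mathcal L$, and put $\langle P,R\rangle=\hat h(P+R)-\hat h(P-R)$. This is a symmetric biadditive form, positive definite on $E(L)\otimes\mathbb R$ [Si, VIII.9]. The canonical and naive heights differ by a bounded function, so
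$$\sum_wn_w\lambda_w(P,R)=\langle P,R\rangle+O(1),\tag{2}$$
with an absolute implied constant.

**Lemma 5.1.** *There is an integer $c\geq 2$, depending only on $E$, with the following property. Put $\kappa_w=\big|\log|c|_w\big|$. For every number field $F\subseteq L$ and all $P,P',R\in E(F)$, there is $u\in F^\times$ such that*
$$\big|\lambda_w(P+P',R)-\lambda_w(P,R)-\lambda_w(P',R)-\log|u|_w\big|\le\kappa_w\quad\text{for all }w.$$

*Proof.* The bundle $\mathcal L^{-1}=x^*\mathcal O(-1)$ is a subbundle of the trivial bundle of rank two. So the norms $\|\cdot\|_w$ give it a metric at every place. The vector $\mathbf x(P)$ is a basis of its fibre at $P$.

Let $p_1,p_2,p_3:E^3\to E$ be the projections. Consider the class
$$-\Lambda(p_1+p_2,p_3)+\Lambda(p_1,p_3)+\Lambda(p_2,p_3).$$
It is represented by a tensor product $\mathcal M$ of six pullbacks of $\mathcal L^{\pm1}$, which inherits metrics. By Lemma 2.2, $\mathcal M$ has a nowhere vanishing section $s$ defined over $\mathbb Q$.

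Outside finitely many primes, the curve, the six maps to $\mathbb P^1$ and this trivialization extend to integral models. There $\|s\|_w=1$. Above each remaining place of $\mathbb Q$, the function $\log\|s\|_w$ is bounded independently of $F$. This is the standard fact that two local heights for the same divisor on a projective variety differ by a bounded function [BG, §§2.2, 2.7]. So $\big|\log\|s\|_w\big|\le\kappa_w$ for all $w$, once $c$ is sufficiently large and divisible.

The six vectors $\mathbf x(\cdot)$ give a basis $\eta$ of the fibre of $\mathcal M$ at $(P,P',R)$, with
$$\log\|\eta\|_w=\lambda_w(P+P',R)-\lambda_w(P,R)-\lambda_w(P',R).$$
Define $u$ by $\eta=u\,s(P,P',R)$. ∎

For $P,R\in E(L)$, define
$$\Phi(P,R)\iff\exists z\in L^\times\ \ \forall w\quad\log|z|_w+\kappa_w\le\lambda_w(P,R).$$
Here $w$ runs over the places of any number field in $L$ over which $z,P,R$ are defined.

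This relation is definable. The inequalities at the finite places say that both coordinates of $(z/c)\,\mathbf x(P-R)$ lie in the $\mathcal O_L$-module generated by the coordinates of $\mathbf x(P+R)$. Those at the real places say that
$$\mathbf x(P+R)\cdot\mathbf x(P+R)-c^2z^2\,\mathbf x(P-R)\cdot\mathbf x(P-R)$$
is totally nonnegative, where the dot is the standard scalar product.

We check the hypotheses of Lemma 2.1.

* (a) Let $z,z'$ witness $\Phi(P,R)$ and $\Phi(P',R)$. With $u$ as in Lemma 5.1, we have $\lambda_w(P+P',R)\ge\log|zz'u|_w+2\kappa_w-\kappa_w$. So $zz'u$ witnesses $\Phi(P+P',R)$.
* (b) By (2) and the product formula, $\Phi(P,R)$ implies $\langle P,R\rangle\ge-c_0$ for an absolute constant $c_0$. By (a), the same bound holds with $nP$ in place of $P$, for all $n\geq1$. Hence $\langle P,R\rangle\ge0$.
* (c) Suppose $\langle P,R\rangle>0$, and fix $F$ with $P,R\in E(F)$. By (2), the sum $\sum_wn_w(\lambda_w(P,mR)-\kappa_w)$ tends to infinity with $m$. Once it exceeds a constant depending only on $F$, Minkowski's theorem gives a witness $z\in F^\times$ for $\Phi(P,mR)$.

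Thus $C(Q)$ is definable and contains all positive multiples of $Q$. Each of its points has a positive multiple in $E(\mathbb Q)$.

Let $\mathbb Q^{\rm tr}$ be the field of all totally real algebraic numbers. For every $n$, the group $E(\mathbb Q^{\rm tr})[n]$ is Galois-stable. It is also cyclic, because it embeds in $E(\mathbb R)$. By the theorem of Mazur and Kenku [Ma, Ke], a Galois-stable finite cyclic subgroup of an elliptic curve over $\mathbb Q$ has order at most $163$. So $e=163!$ kills the torsion of $E(\mathbb Q^{\rm tr})$.

For $P\in C(Q)$ and $\sigma\in\operatorname{Gal}(\mathbb Q^{\rm tr}/\mathbb Q)$, the point $\sigma P-P$ is torsion. Hence $eP\in E(\mathbb Q)$. Therefore
$$Y=\{y(eP):P\in C(Q),\ eP\ne o\}$$
is a definable subset of $\mathbb Q$. It is dense in $\mathbb R$, because the positive multiples of $eQ$ are dense in $E(\mathbb R)$.

We claim that, for $z\in\mathcal O_L$,
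$$z\in\mathbb Z\iff\exists r\in Y\ \ \big(1-9(z-r)^2\text{ is totally nonnegative}\big).$$
Density gives the forward implication. Conversely, if such an $r$ exists, then all conjugates of $z$ lie in an interval of length $2/3$. The difference of two conjugates is then an algebraic integer all of whose conjugates have absolute value less than $1$, so it is zero. Thus $z\in\mathbb Q\cap\mathcal O_L=\mathbb Z$. This proves Theorem D(1). ∎

## 6. The Siegel theorem without (R4)

Let $\pi\in K$ be a uniformizer at $\mathfrak p$, and let $q$ be the size of the residue field. The Kochen operator is
$$\gamma(X)=\frac1\pi\cdot\frac{X^q-X}{(X^q-X)^2-1}.$$
For a field $F\supseteq K$, let $\gamma(F)$ be its set of values at the elements of $F$ where it is defined.

Call a valuation $v$ of $F$, of any rank, *$\mathfrak p$-adic* if it lies above $\mathfrak p$, has residue field $\mathbb F_q$, and has $v(\pi)$ as its least positive value. Such a valuation is nonnegative on $\gamma(F)$. Let $R_{\mathfrak p}(F)$ be the intersection of the $\mathfrak p$-adic valuation rings of $F$.

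For $g\in\mathcal O_{\mathfrak p}[X_1,\dots,X_n]$, let $R_{g,n}(F)$ be the set of roots in $F$ of monic polynomials of degree at most $n$ whose other coefficients have the form
$$\frac a{1+\pi b},\qquad a,b\in g(\gamma(F),\dots,\gamma(F)).$$
Kochen's representation theorem, in the form given in [MU, Theorem 2.5 and §3], does not use (R4). It states that
$$R_{\mathfrak p}(F)=\bigcup_{g,n}R_{g,n}(F)\quad\text{for every field }F\supseteq K.\tag{3}$$
Theorem E asserts that one finite set of pairs $(g,n)$ suffices in (3) for all finite extensions $F/K$.

We follow the strategy of [ADF] and [MU]. The new point is Step 1, which replaces the use of (R4) by a direct argument.

**Proof of Theorem E.** Choose a separable quadratic extension $K_1/K$ in which $\mathfrak p$ is inert. Let $A_1$ be the cyclic algebra $(K_1/K,\pi)$. By weak approximation, choose a separable quadratic extension $K_2/K$ in which $\mathfrak p$ is inert and all other places of $\Delta(A_1)$ split. Put $A_2=(K_2/K,\pi)$. Then $\Delta(A_1)\cap\Delta(A_2)=\{\mathfrak p\}$.

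For a field $F\supseteq K$, put $U(F)=T(A_1\otimes F)+T(A_2\otimes F)$ and
$$W(F)=\Big\{\frac{x}{1+\pi s^2y}:\ x,y\in U(F),\ s\in\gamma(F),\ 1+\pi s^2y\neq0\Big\}.$$

*Step 1: $W(F)\subseteq R_{\mathfrak p}(F)$ for every field $F\supseteq K$.* It suffices to show that $S(A_i\otimes F)\subseteq\mathcal O_v$ for every $\mathfrak p$-adic valuation $v$. We may replace $F$ by its henselization.

In an integral basis at $\mathfrak p$, the norm form of $K_i/K$ has anisotropic reduction over $\mathbb F_q$. So it is anisotropic over $F$, and its nonzero values have valuation in $2v(F^\times)$. Since $v(\pi)$ is the least positive value, $\pi$ is not a norm. Hence $A_i\otimes F$ is a division algebra.

Suppose an element $\alpha$ has reduced norm $1$ and reduced trace $\tau$ with $v(\tau)<0$. By Hensel's lemma, $X^2-\tau X+1$ has two distinct roots in $F$. In a division algebra, $\alpha$ must equal one of them. Then its reduced characteristic polynomial is $(X-\alpha)^2$, a contradiction.

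*Step 2: $R_{\mathfrak p}(F)\subseteq W(F)$ for finite $F/K$.* By Theorem 4.1 and weak approximation, $U(F)$ contains every element that is integral at all places above $\mathfrak p$.

Let $\Sigma$ be the set of places above $\mathfrak p$ that are not $\mathfrak p$-adic. For each $w\in\Sigma$ there is $z_w\in F$ with $w(\pi\gamma(z_w)^2)\le0$. If the ramification index exceeds one, take a uniformizer at $w$. Otherwise take a unit at which $\gamma$ is defined and whose residue lies outside $\mathbb F_q$. By weak approximation, there is a single $s\in\gamma(F)$ with $w(\pi s^2)\le0$ for all $w\in\Sigma$.

Let $r\in R_{\mathfrak p}(F)$. Choose $y$ integral above $\mathfrak p$, with $1+\pi s^2y\ne0$, and so close to $-1/(\pi s^2)$ at the places of $\Sigma$ that $x=r(1+\pi s^2y)$ is integral at them. Then $x$ is integral at all places above $\mathfrak p$. So $x,y\in U(F)$ and $r\in W(F)$.

*Step 3: compactness.* The sets $W(F)$ and $R_{g,n}(F)$ are defined by formulas over $K$ that do not depend on $F$. By Step 1 and (3), the sets $R_{g,n}(F)$ cover $W(F)$ in every field extension of $K$. By the compactness theorem, one finite family of them covers $W(F)$ for all $F$. By Step 2, this family covers $R_{\mathfrak p}(F)$ whenever $F/K$ is finite. ∎
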